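\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dy}{\,\mathrm{d}y}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\oW}{\overline W}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1. }}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\title[Homogenization with determinant constraints]{$\Gamma$-convergence for periodic homogenization in nonlinear elasticity with determinant constraints}
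\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that periodic hyperelastic energies subject to $\det\nabla u=1$ or $\det\nabla u>0$ $\Gamma$-converge to the functional given by the multi-cell formula of Braides and M\"uller. The result holds in every dimension, for growth conditions that treat a deformation and its inverse alike. The model case is an incompressible density comparable to $|F|^p+|\adj F|^p$ with $p>d$, which in the plane is ordinary $p$-growth. Neither convexity of the density nor smallness of the strain is assumed. The key step is a way of changing boundary values that respects the constraint.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $d\geq2$, let $\Omega\subset\R^d$ be a bounded Lipschitz domain and let $Y=(0,1)^d$. We study the limit $\e\to0$ of the elastic energies
\[
F_\e(u)=\int_\Omega W(\tfrac x\e,\nabla u)\dx,\qquad u\in W^{1,1}(\Omega)^d,
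\]
where $W(\cdot,F)$ is $Y$-periodic. For finite densities of $p$-growth, Braides \cite{Br} and M\"uller \cite{Mu} identified the $\Gamma$-limit as the integral functional with density
\begin{equation}\label{eq:cell}
\oW(F)=\inf_{k\in\N}\ \inf_{\varphi\in W^{1,p}_0(kY)^d}\fint_{kY}W(y,F+\nabla\varphi)\dy.
\end{equation}
In elasticity, however, $W$ is infinite outside $GL^+:=\{\det F>0\}$, or even outside $\{\det F=1\}$. These sets are not convex. Thus the theory of unbounded integrands with convex effective domain (see e.g.\ \cite{AMZ}) does not apply, while the results of \cite{NS} concern small loads.

The work closest to ours is that of Ruf and Sch\"affner \cite{RS}. For incompressible materials they bound the $\Gamma$-$\limsup$ of $F_\e$ by $\int_\Omega W_{\rm hom}(\nabla u)\dx$, where $W_{\rm hom}\geq\oW$ is defined as in \eqref{eq:cell} but with Lipschitz competitors. They leave open a matching lower bound, the use of Sobolev competitors, and the compressible case. The lower bound is a known difficulty even when $W$ does not depend on $x$, see \cite[Problem~1]{Ball02}. The relaxation theorem of Conti and Dolzmann \cite{CD} assumes that the quasiconvex envelope is polyconvex, and the planar semicontinuity results of \cite{AFGKK} rest on a strengthened form of quasiconvexity. Constructions that respect the constraint are available for planar sequences that are uniformly bi-Lipschitz \cite{BKr} or uniformly quasiconformal \cite{BKa}, and for $p<d$ \cite{KRW}, where the constraint is lost in the limit.

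Here we determine the $\Gamma$-limit for a class of incompressible and compressible materials. The upper bound needs only the first of the following two assumptions.

\begin{assumption}\label{A1}
Let $\Sigma=\{\det F=1\}$ (incompressible case) or $\Sigma=GL^+$ (compressible case). The Carath\'eodory function $W:\R^d\times\Sigma\to[0,\infty)$ is $Y$-periodic in the first variable and is extended by $+\infty$ for $F\notin\Sigma$. There are $c\geq1$ and a continuous $\Psi:\Sigma\to[1,\infty)$ such that for a.e.\ $y$ and all $F,G\in\Sigma$
\[
\Psi(FG)\leq c\Psi(F)\Psi(G),\qquad |F|\leq c\Psi(F),\qquad W(y,F)\leq c\Psi(F).
\]
\end{assumption}

\begin{assumption}\label{A2}
Assumption~\ref{A1} holds, and $W\geq\frac1c\Psi-c$ on $\R^d\times\Sigma$. Moreover, $\Psi$ is the restriction of a continuous polyconvex function $\Psi:GL^+\to[1,\infty)$ such that, for some $p>d$ and all $F,G\in GL^+$,
\begin{equation}\label{eq:Psi}
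\Psi(FG)\leq c\Psi(F)\Psi(G),\qquad |F|^p\leq c\Psi(F),\qquad \Psi(F^{-1})\det F\leq c\Psi(F).
\end{equation}
\end{assumption}

\begin{remark}\label{R:ex}
Polyconvexity is asked only of the comparison function $\Psi$, not of $W$. For $p>d$ and $s\geq1$, the function
\[
\Psi(F)=1+|F|^p+\frac{|\adj F|^p}{(\det F)^{p-1}}+(\det F)^s+(\det F)^{1-s}
\]
is polyconvex and satisfies \eqref{eq:Psi}; note that its third term is $|F^{-1}|^p\det F$. Hence Assumption~\ref{A2} holds whenever $1+W$ is comparable on $\Sigma$ to
\begin{enumerate}
\item[(I)] $|F|^p$, in the incompressible case with $d=2$ and $p>2$;
\item[(II)] $|F|^p+|\adj F|^p$, in the incompressible case with $p>d\geq2$, as for the Ogden densities $\sum_i a(y)\lambda_i^p+b(y)\lambda_i^{-p}$ in the principal stretches $\lambda_i$, with $a,b$ bounded and uniformly positive;
\item[(III)] the function $\Psi$ above, in the compressible case. Then $W\to\infty$ as $\det F\to0$.
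\end{enumerate}
\end{remark}

Our main result reads as follows.

\begin{theorem}\label{T:main}
Let Assumption~\ref{A2} hold and define $\oW$ by \eqref{eq:cell}. Then for every $u\in W^{1,1}(\Omega)^d$:
\begin{enumerate}
\item[(i)] if $u_\e\to u$ in $L^1(\Omega)^d$, then $\liminf_{\e\to0}F_\e(u_\e)\geq\int_\Omega\oW(\nabla u)\dx$;
\item[(ii)] there are $u_\e\in u+W^{1,1}_0(\Omega)^d$ with $u_\e\to u$ in $L^1(\Omega)^d$ and $F_\e(u_\e)\to\int_\Omega\oW(\nabla u)\dx$.
\end{enumerate}
The density $\oW$ is infinite outside $\Sigma$. On $\Sigma$ it is continuous and satisfies $\frac1c\Psi-c\leq\oW\leq c\Psi$. It is $W^{1,p}$-quasiconvex, that is, $\oW(F)\leq\int_Y\oW(F+\nabla\varphi)\dy$ for all $F$ and all $\varphi\in W_0^{1,p}(Y)^d$.
\end{theorem}

For homogeneous materials we obtain a positive answer to \cite[Problem~1]{Ball02} within this class of densities, with quasiconvexity understood in the $W^{1,p}$ sense of \cite{BM}.

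\begin{corollary}\label{C:lsc}
Let $W=W(F)$ satisfy Assumption~\ref{A2}. Then $u\mapsto\int_\Omega W(\nabla u)\dx$ is sequentially weakly lower semicontinuous on $W^{1,p}(\Omega)^d$ if and only if $W$ is $W^{1,p}$-quasiconvex. In that case it attains its minimum on $u_0+W_0^{1,p}(\Omega)^d$ for every $u_0$ of finite energy.
\end{corollary}

If only Assumption~\ref{A1} holds, we define $\oW(F)$ for $F\in\Sigma$ by taking the infimum in \eqref{eq:cell} over all bounded $\varphi\in W^{1,1}_0(kY)^d$ with $F+\nabla\varphi\in\Sigma$ a.e.\ and $\Psi(F+\nabla\varphi)\in L^1$. Under Assumption~\ref{A2} these are exactly the competitors of finite energy, so the two definitions agree.

\begin{theorem}\label{T:upper}
Let Assumption~\ref{A1} hold, and let $u\in W^{1,1}(\Omega)^d$ satisfy $\nabla u\in\Sigma$ a.e.\ and $\Psi(\nabla u)\in L^1(\Omega)$. Then there are $u_\e\in u+W_0^{1,1}(\Omega)^d$ with $u_\e\to u$ in $L^1(\Omega)^d$ and $\limsup_{\e\to0}F_\e(u_\e)\leq\int_\Omega\oW(\nabla u)\dx$.
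\end{theorem}

Theorem~\ref{T:upper} contains the upper bound of \cite{RS}. Indeed, under the hypotheses made there, $\Psi=1+W_{\rm hom}$ is continuous and satisfies Assumption~\ref{A1}, and $\oW\leq W_{\rm hom}$. It also covers compressible densities comparable to $|F|^p+|\adj F|^q+(\det F)^{-s}$ with arbitrary $p,q\geq1$ and $s>0$.

\medskip
We briefly describe the proofs. As in \cite{CD,RS}, recovery sequences are compositions, and we borrow from \cite{CD} the observation that a composition of two maps of finite energy has finite energy after a generic shift. We insert the shift \emph{between} the two maps, where it does not disturb the phase $x/\e$.

For the lower bound, a map $h$ that is uniformly close to the identity has to be changed in a thin layer so that it equals the identity on a sphere. For homeomorphisms this is the deformation theorem of Edwards and Kirby \cite{EK}, based on Kirby's torus trick \cite{Ki}. Its bi-Lipschitz version is due to Sullivan \cite{Su}, see also \cite{TV}. We follow their scheme: pull $h$ back by an immersion of a perforated domain, and then fill the holes. The filling uses the wrapping construction of \cite{EK,Si} and an infinite repetition in the spirit of \cite{Ma}.

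In Sobolev classes this scheme meets an obstacle. It involves maps $h^{-1}\circ\phi\circ h$, where $\phi$ must be generic for the energy to be finite, but must be the identity where the two factors are to cancel. At the interface between these two regimes the energy estimate blows up. Our main observation is that it blows up only like a power of the distance, and that such a singularity along a sphere disappears when the sphere is collapsed to a point. A further use of the immersion allows us to place the interface on the boundaries of small holes, which can be collapsed.

Section~\ref{S:prelim} collects preliminary facts and Section~\ref{S:upper} contains the proof of Theorem~\ref{T:upper}. The change of boundary values is carried out in Section~\ref{S:glue}. In Section~\ref{S:lower} we deduce Theorem~\ref{T:main} and state what remains open.

\section{Preliminary results and properties of \texorpdfstring{$\oW$}{W}}\label{S:prelim}

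We begin with the cell formula. Call $v$ a \emph{cell deformation} if $v-\id$ is the $kY$-periodic extension of a bounded function in $W_0^{1,1}(kY)^d$ for some $k$, with $\nabla v\in\Sigma$ a.e.\ and $\Psi(\nabla v)\in L^1(kY)$. For $F\in\Sigma$ put $e_v(F)=\fint_{kY}W(y,F\nabla v)\dy$.

\begin{lemma}\label{L:cell}
Under Assumption~\ref{A1}, each $e_v$ is continuous, $e_v\leq C_v\Psi$, and $\oW=\inf_ve_v$ on $\Sigma$. The infimum can be restricted to a countable family. In particular, $\oW$ is upper semicontinuous on $\Sigma$ and $\oW\leq c\Psi$. Under Assumption~\ref{A2}, for every ball $B$, every $F\in\Sigma$ and all $\varphi_\e\in W_0^{1,p}(B)^d$,
\begin{equation}\label{eq:ball}
\liminf_{\e\to0}\fint_BW(\tfrac x\e,F+\nabla\varphi_\e)\dx\geq\oW(F).
\end{equation}
\end{lemma}

\begin{proof}
The bound $W(y,F\nabla v)\leq c^2\Psi(F)\Psi(\nabla v)$ and dominated convergence give the properties of $e_v$. The substitution $\varphi=F(v-\id)$ gives $\oW=\inf_ve_v$. Countably many $v$ suffice by Lindel\"of's theorem, applied to the open sets $\{(F,t):e_v(F)<t\}$.

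For \eqref{eq:ball}, fix $\eta>0$ and $v$ with $e_v(F)\leq\oW(F)+\eta$. Let $Q\supset B/\e$ be a cube with vertices in $\Z^d$ and $|Q|\leq C|B/\e|$. Use the competitor that equals $\e^{-1}\varphi_\e(\e\,\cdot)$ on $B/\e$, equals $F(v-\id)$ on the period cells of $v$ contained in $Q\setminus(B/\e)$, and vanishes elsewhere. This gives
\[
|Q|\,\oW(F)\leq\e^{-d}\int_BW(\tfrac x\e,F+\nabla\varphi_\e)\dx+|Q\setminus(B/\e)|\,(\oW(F)+\eta)+O(\e^{1-d}).
\]
Rearrange, divide by $|B/\e|$, and let first $\e\to0$ and then $\eta\to0$.
\end{proof}

Next we introduce the shifts. For $\chi\in C_c^\infty(\R^d)$ and $|a|\leq1$, let $T^\chi_a$ be the time-one map of the divergence-free field $\frac1{d-1}\operatorname{div}\big(\chi\,(a\otimes x-x\otimes a)\big)$, which equals $a$ in the interior of $\{\chi=1\}$. Then $T_a^\chi$ is a volume-preserving diffeomorphism, it is the identity outside $\operatorname{supp}\chi$, and $\|T^\chi_a-\id\|_{C^1}\leq C_\chi|a|$. Moreover, $T_a^\chi(x)=x+a$ if $\chi=1$ on $B(x,2|a|)$.

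A \emph{random map} is a continuous map that depends measurably on a parameter, which is uniformly distributed in a finite product of balls. We write $\EE$ for the mean over this parameter.

\begin{lemma}\label{L:chain}
Let $U,V\subset\R^d$ be bounded and open, $g\in W^{1,1}(U)^d$ and $f\in W^{1,1}_{\rm loc}(V)^d$. Let $\phi$ be a random, uniformly Lipschitz map of $\R^d$. Suppose that for a.e.\ $x\in U$ the law of $\phi(g(x))$ has a density bounded by $C\mathbf 1_{V'}$, where $C$ and $V'\Subset V$ do not depend on $x$. Then almost surely $f\circ\phi\circ g\in W^{1,1}(U)^d$, with gradient $\nabla f(\phi\circ g)\nabla(\phi\circ g)$.
\end{lemma}

\begin{proof}
Take $f_n\in C_c^\infty(\R^d)^d$ with $\sum_n\|f_n-f\|_{W^{1,1}(V')}<\infty$. By Fubini's theorem,
\[
\EE\sum_n\int_U\big(|f_n-f|+|\nabla f_n-\nabla f|\big)(\phi\circ g)\,(1+|\nabla g|)\dx<\infty.
\]
Hence, almost surely, we may pass to the limit in the chain rule for $f_n\circ\phi\circ g$.
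\end{proof}

Let $\sigma:\R^d\to[0,\infty)$ be $1$-Lipschitz. A maximal disjoint family of balls $B(y_i,\sigma(y_i)/300)$ yields a \emph{Whitney cover} of $\{\sigma>0\}$ by the balls $B_i=B(y_i,\sigma(y_i)/100)$. The tripled balls $3B_i$ can be sorted into $n=n(d)$ families of pairwise disjoint balls.

\begin{lemma}\label{L:random}
For such $\sigma$ there is a random volume-preserving $C$-bi-Lipschitz map $\phi$ of $\R^d$ with $|\phi-\id|\leq\sigma/200$, such that the law of $\phi(y)$ has a density bounded by $C\sigma(y)^{-d}$ whenever $\sigma(y)>0$. Here $C=C(d)$.
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(B(0,3))$ with $\chi=1$ on $B(0,5/2)$. Let $a_1,\dots,a_n$ be independent and uniform in $B(0,a_0)$. Let $\phi_m$ be the rescaled copy of $T^\chi_{a_m}$ on each ball $3B_i$ of the $m$-th family, and the identity elsewhere. For small $a_0=a_0(d)$, the map $\phi=\phi_n\circ\dots\circ\phi_1$ is $C$-bi-Lipschitz, and all partial compositions move $y$ by at most $\sigma(y)/200$. Suppose that $y\in B_i$, with $B_i$ in the $m$-th family. The first $m-1$ maps leave $y$ in $2B_i$, where $\phi_m$ is the translation by $a_m\sigma(y_i)/100$. The remaining maps preserve volume. Conditioning on all parameters except $a_m$ gives the bound on the density.
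\end{proof}

For the rest of this section let Assumption~\ref{A2} hold. A \emph{deformation} of a bounded open set $U$ is a continuous $w\in W^{1,p}(U)^d$ with $\det\nabla w>0$ a.e.\ and
\[
E(w,U):=\int_U\Psi(\nabla w)\dx<\infty .
\]
It is \emph{admissible} if $\nabla w\in\Sigma$ a.e. Since $p>d$, deformations satisfy the area formula, and images and preimages of null sets are null. In particular, the chain rule holds for compositions with bi-Lipschitz maps on either side. We set $\gamma=1-d/p$. The next lemma is a local form of Ball's invertibility theorem \cite{Ball81}, with essentially his proof.

\begin{lemma}\label{L:inverse}
Let $w$ be a deformation of $U$ with $|w-\id|\leq\delta$, and let $V=\{y\in U:\dist(y,\partial U)>\delta\}$. Then
\begin{equation}\label{eq:degree}
\int_U\zeta(w)\det\nabla w\dx=\int_V\zeta\dy\qquad\text{for all }\zeta\in C_c(V).
\end{equation}
Every point of $V$ has exactly one preimage, and $w^{-1}$ is a deformation of $V$ with $E(w^{-1},V)\leq cE(w,U)$. It is admissible if $w$ is.
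\end{lemma}

\begin{proof}
The affine homotopy to the identity shows that $w$ has degree one over $V$, which gives \eqref{eq:degree}. By the area formula, a.e.\ $y\in V$ has a unique preimage $v(y)$. For $\zeta\in C_c^\infty(V)$ the Piola identity yields
\[
\int_Vv_i\,\partial_j\zeta\dy=\int_Ux_i\sum_k(\adj\nabla w)_{kj}\,\partial_k(\zeta\circ w)\dx=-\int_U(\adj\nabla w)_{ij}\,\zeta(w)\dx .
\]
Thus $\nabla v=(\nabla w)^{-1}\circ v$, and \eqref{eq:Psi} gives the energy bound. So $v\in W^{1,p}(V)^d$ has a continuous representative. The identities $w\circ v=\id$ on $V$ and $v\circ w=\id$ on $w^{-1}(V)$ hold a.e., hence everywhere.
\end{proof}

In the incompressible case we need two more tools. Let $w$ be admissible on a spherical shell $A$, with $|w-\id|\leq\delta$ and $\delta$ small compared to the width of $A$. Let $\chi\in C(\R^d)$ equal $1$ within distance $2\delta$ of the inner component of $\R^d\setminus A$, and $0$ within distance $2\delta$ of the outer one. By \eqref{eq:degree}, the \emph{flux} $\int_A(\chi\circ w-\chi)\dx$ does not depend on $\chi$ and is unchanged on passing to a concentric subshell. We call $w$ \emph{balanced} if its flux is zero. By \eqref{eq:degree}, this is so if $w$ is admissible and $\delta$-close to the identity on the full ball. By a change of variables, inverses and rescalings of balanced maps are balanced.

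The second tool is due to Dacorogna and Moser \cite{DM}.

\begin{lemma}\label{L:DM}
Let $D$ be a ball or a spherical shell and $\beta\in(0,1)$. If $\fint_DJ=1$ and $\|J-1\|_{C^\beta(\overline D)}$ is small enough, there is a diffeomorphism $\psi=\Theta[J]$ of $\overline D$ with
\[
\det\nabla\psi=J,\qquad\psi=\id\text{ on }\partial D,\qquad\|\psi-\id\|_{C^{1,\beta}}\leq C\|J-1\|_{C^\beta}.
\]
The map $\Theta:C^\beta\to C^{1,\beta}$ is continuous.
\end{lemma}

Indeed, by \cite{DM} the divergence has a bounded linear right inverse $\mathcal R$ from the $C^\beta$ functions of mean zero to the $C^{1,\beta}$ fields vanishing on $\partial D$. The contraction principle gives $\xi=\psi-\id$ as the small solution of $\xi=\mathcal R(J+\operatorname{div}\xi-\det(I+\nabla\xi))$, and it also gives the continuous dependence. We always extend $\Theta[J]$ by the identity to a bi-Lipschitz map of $\R^d$.

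\section{The upper bound -- proof of Theorem~\ref{T:upper}}\label{S:upper}

\begin{proof}[Proof of Theorem~\ref{T:upper}]
\step1 Construction. Fix $\eta\in(0,1]$. By Lemma~\ref{L:cell} and inner regularity, there are finitely many cell deformations $v_i$ and disjoint compact sets $K_i\subset\Omega$, with union $K$, such that
\[
e_{v_i}(\nabla u)\leq\oW(\nabla u)+\eta\ \text{ on }K_i,\qquad\int_{\Omega\setminus K}\Psi(\nabla u)\dx<\eta .
\]
Let $K_i^\e$ be the union of the closed period cells of $\e v_i(\cdot/\e)$ that meet $K_i$. For small $\e$ these sets are disjoint, and $|K_i^\e\setminus K_i|\to0$. Put $w_\e=\e v_i(\cdot/\e)$ on $K_i^\e$ and $w_\e=\id$ outside $K^\e=\bigcup_iK_i^\e$. Then $w_\e\to\id$ uniformly. Choose $\chi\in C_c^\infty(\Omega)$ with $\chi=1$ near $K$. For $a$ uniform in $B(0,s)$ and $\e\ll s\ll1$, set
\[
u_{\e,a}=u\circ T_a^\chi\circ w_\e .
\]
This map equals $u(w_\e+a)$ near $K^\e$ and $u\circ T_a^\chi$ outside $K^\e$. By Lemma~\ref{L:chain} it belongs to $u+W_0^{1,1}(\Omega)^d$ for a.e.\ $a$.

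\step2 Estimates. For small $s$, a change of variables gives
\[
\int_{\Omega\setminus K^\e}W(\tfrac x\e,\nabla u_{\e,a})\dx\leq C\int_{\Omega\setminus(K+a)}\Psi(\nabla u)\dx\leq C\eta,
\]
where $C$ depends only on $c$ and $\Psi$. On $K_i^\e$ we substitute $y=w_\e(x)+a$ and find
\[
\EE\int_{K_i^\e}W(\tfrac x\e,\nabla u_{\e,a})\dx=\frac1{|B(0,s)|}\int_\Omega\int_{K_i^\e\cap\{|w_\e-y|<s\}}W\big(\tfrac x\e,\nabla u(y)\nabla v_i(\tfrac x\e)\big)\dx\dy .
\]
For fixed $y$ the inner integrand is a rescaled periodic $L^1$ function. It is therefore equi-integrable and converges weakly to $e_{v_i}(\nabla u(y))$. The inner domain converges in measure to $K_i\cap B(y,s)$, and the inner integral is at most $C_{v_i}\Psi(\nabla u(y))$. Hence, as $\e\to0$, the right-hand side tends to
\[
\int_\Omega\frac{|K_i\cap B(y,s)|}{|B(y,s)|}\,e_{v_i}(\nabla u(y))\dy,
\]
which in turn tends to $\int_{K_i}e_{v_i}(\nabla u)\dy$ as $s\to0$. Finally,
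\[
\EE\|u_{\e,a}-u\|_{L^1}\leq\EE\|u\circ T_a^\chi-u\|_{L^1}+2^d\int_{K^\e}\fint_{B(x,2s)}|u(y)-u(x)|\dy\dx,
\]
and this vanishes as $\e\to0$ and then $s\to0$. So for a suitable $s$ and all small $\e$ there is $a$ with
\[
F_\e(u_{\e,a})+\eta^{-1}\|u_{\e,a}-u\|_{L^1}\leq\int_\Omega\oW(\nabla u)\dx+(C+|\Omega|+1)\eta .
\]
A diagonal argument as $\eta\to0$ completes the proof.
\end{proof}

\section{Changing boundary values under the constraint}\label{S:glue}

Throughout this section Assumption~\ref{A2} holds, and constants may depend on $d,p,c,\Psi$. We write $B_R=B(0,R)$. The proofs are written for the incompressible case. In the compressible case one omits the word ``balanced'' and all corrections of the Jacobian. Our goal is the following.

\begin{proposition}\label{P:glue}
For every $M\geq1$ there is $C(M)$, and for every $r\in(0,\frac1{100}]$ there is $\delta=\delta(M,r)>0$, with the following property. Let $h$ be admissible on $B_2$ with
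\[
|h-\id|\leq\delta,\qquad E(h,B(x,r))\leq Mr^d\quad\text{for all }x\in B_{3/2}.
\]
Then there is an admissible $v\in\id+W_0^{1,p}(B_1)^d$ with $v=h$ on $B_{1-6r}$ and $E(v,B_1\setminus B_{1-6r})\leq C(M)r$.
\end{proposition}

The dependence of $C(M)$ on $M$ will be irrelevant, because after a blow-up the energy is evenly distributed on every fixed scale $r$.

In the next two lemmas $S=\partial B_R$ with $1\leq R\leq18$, $S^t=\{\dist(\cdot,S)<t\}$ and $r\in(0,\frac1{100}]$. We first construct an immersion that enlarges the Whitney balls of $\R^d\setminus S$ to the common size $r$. We use the immersion theorem for open manifolds \cite[Theorem~A]{Ph}: if $X,X'$ are manifolds of equal dimension and $X$ has no compact component, then $f\mapsto\mathrm df$ induces a bijection from the regular homotopy classes of immersions $X\to X'$ to the homotopy classes of fibrewise invertible bundle maps $TX\to TX'$.

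\begin{lemma}\label{L:imm}
There are $\theta\in(0,10^{-3})$ and $C$, depending only on $d$, such that the following holds with $\ell=\theta\min\{r,\dist(\cdot,S)\}$. There is a set $Z$ for which the balls $B(z,100\ell(z))$, $z\in Z$, are pairwise disjoint and lie in $S^{2r}\setminus S$. Writing
\[
P_s=S^{10r}\setminus\Big(S\cup\bigcup_{z\in Z}\overline B(z,s\ell(z))\Big),
\]
there is a smooth $\alpha:P_{1/4}\to\R^d$ with $\alpha=\id$ outside $S^r$, $|\alpha-\id|\leq r$, $\det\nabla\alpha>0$ and
\begin{equation}\label{eq:alpha}
|\nabla\alpha|\leq Cr/\ell,\qquad|(\nabla\alpha)^{-1}|\leq C\ell/r,\qquad|\nabla^2\alpha|\leq Cr/\ell^2.
\end{equation}
\end{lemma}

\begin{proof}
\step1 Periodic models. Let $X_s=\{\dist(\cdot,\Z^d)>s\}$. The immersion theorem gives a $\Z^d$-periodic immersion $Q:X_0\to\R^d$ such that $\nabla Q$ is homotopic to the constant $I$ among periodic maps into $GL^+$. It also gives a regular homotopy $(Q_t)_{t\in[0,1]}$ of $2\Z^d$-periodic immersions of $X_0$ from $Q(\cdot/2)$ to $Q$. Fix $\Lambda$ so large that $\mu I+\Lambda\nabla Q_t\in GL^+$ on $\overline{X_{1/8000}}$ for all $\mu,t\in[0,1]$.

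Then $\id+\Lambda Q$ induces an immersion $X_{1/8000}/\Z^d\to\R^d/\Z^d$ whose differential is homotopic to that of the inclusion. Lifting a regular homotopy, we obtain periodic maps $Q^0_t$ such that $\id+Q_t^0$ is an immersion, $Q^0_0=0$ and $Q_1^0=\Lambda Q$. (A constant left over from the lift is removed by subtracting $t$ times that constant.) Put $Q_t^j=\Lambda Q_t$ for $j\geq1$. We use these families only on $\overline{X_{1/4000}}$, which is compact modulo the periods. There we may take them smooth in both variables and independent of $t$ near $t=0$ and $t=1$. The matrices $2^{-j}I+\nabla Q_t^j$, $j\geq0$, then range in a compact subset of $GL^+$.

\step2 Definition of $\alpha$. For a large $n_0=n_0(d)$ let
\[
\theta=\frac1{400n_0},\qquad s_j=\frac{2^{-j}r}{n_0},\qquad\tau=\log_2\frac r{\dist(\cdot,S)},\qquad A_j=\{j\leq\tau\leq j+1\}\quad(j\geq0).
\]
Let $Z=\bigcup_jZ_j$, where $Z_j=\{z\in s_j\Z^d:\dist(z,A_j)\leq s_j\}$. For $z\in Z_j$ we have $s_j/1000\leq\ell(z)\leq s_j/300$. Distinct points $z\in Z_j$ and $z'\in Z_{j'}$ with $j\leq j'$ both belong to $s_{j'}\Z^d$, so $|z-z'|\geq300\ell(z')$. Since $\ell$ is $\theta$-Lipschitz, the assertion on the balls follows. Moreover, $x/s_j\in X_{1/4000}$ for $x\in A_j\cap P_{1/4}$. For such $x$ set
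\[
\alpha(x)=x+s_0\,Q^j_{\tau(x)-j}(x/s_j),
\]
and let $\alpha=\id$ outside $S^r$. The formulas agree near the interfaces. Since $|\nabla\tau|\leq C2^j/r$ on $A_j$, we have there
\[
2^{-j}\nabla\alpha=2^{-j}I+\nabla Q^j_{\tau-j}(\cdot/s_j)+O(1/n_0),\qquad|\nabla^2\alpha|\leq Cs_0s_j^{-2},\qquad|\alpha-\id|\leq Cr/n_0 .
\]
All claims follow if $n_0$ is large.
\end{proof}

Pulling back by $\alpha$ makes the displacement of a map decay towards $S$, at the price of the holes.

\begin{lemma}\label{L:perf}
For $M\geq1$ and $\eta\in(0,\frac1{100}]$ there is $\delta=\delta(M,\eta,r,S)>0$ with the following property. Let $h$ be admissible and balanced on $S^{10r}$, with $|h-\id|\leq\delta$ and $E(h,B(x,r))\leq Mr^d$ for $x\in S^{9r}$. Then there is an admissible $g$ on $P_1$ such that $g=h$ outside $S^{6r}$, $|g-\id|\leq\eta\ell$, $g$ is balanced on each shell $\{\ell(z)<|x-z|<100\ell(z)\}$, and
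\begin{equation}\label{eq:local}
E\big(g,P_1\cap B(x,\ell(x))\big)\leq C_0M\ell(x)^d\qquad\text{for }x\in S^{9r}\setminus S.
\end{equation}
The constant $C_0$ does not depend on $M,\eta,r$.
\end{lemma}

\begin{proof}
We write $o(1)$ for quantities that tend to zero as $\delta\to0$, uniformly in $h$ and in the position, for fixed $M,r,S$.

\step1 Pull-back. By \eqref{eq:alpha} there are $c_0,c_1>0$ such that, for $x\in P_{1/2}\cap S^{9r}$, the map $\alpha$ is a diffeomorphism of $B(x,c_0\ell(x))$ onto a set lying between $B(\alpha(x),c_1r)$ and $B(\alpha(x),r)$. Let $w(x)$ be the point of $B(x,c_0\ell(x))$ with
\[
\alpha(w(x))=h(\alpha(x)).
\]
Then $|w-\id|\leq C\delta\ell/r$. Outside $S^{2r}$ we have $w=h$, and we use this to define $w$ on all of $P_{1/2}$. Locally $w=\alpha^{-1}\circ h\circ\alpha$, so
\[
\nabla w=\nabla\alpha(w)^{-1}\,\nabla h(\alpha)\,\nabla\alpha .
\]
The scale factors in \eqref{eq:alpha} cancel, and thus $\Psi(\nabla w)\leq C\Psi(\nabla h)\circ\alpha$. A change of variables on the balls $B(x,c_0\ell(x))$ gives \eqref{eq:local} for $w$, with $P_{1/2}$ in place of $P_1$. In the compressible case we take $g=w$.

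\step2 Localization of the error in the Jacobian, following Moser \cite{Mo}. Let $J=\det\nabla w=\det\nabla\alpha/(\det\nabla\alpha)\circ w$. By Morrey's inequality, $w$ and $J$ have bounded $C^\gamma$ seminorms on $P_{3/5}$ when lengths are measured in the local unit $\ell$. In this unit $w-\id$ and $J-1$ are uniformly $o(1)$. By interpolation they are $o(1)$ in $C^{\gamma/2}$.

We choose a partition of unity $(\chi_i)$ on $\R^d\setminus S$ and domains $D_i$ of three kinds.
\begin{enumerate}
\item[(a)] For $z\in Z$, let $\chi_z$ be a rescaled standard cut-off that equals $1$ on $B(z,3\ell(z))$ and is supported in $B(z,4\ell(z))$. Put $D_z=B(z,5\ell(z))$.
\item[(b)] Take a Whitney cover $(B_i)$ for $\sigma=\ell$ and a smooth partition of unity subordinate to $(2B_i)$, with the usual scale-invariant bounds. Keep the functions whose support meets $S^{3r}$, multiply them by $1-\sum_z\chi_z$, and discard those that become zero. Put $D_i=3B_i\subset P_2$.
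\item[(c)] The functions in (a) and (b) sum to $1$ on $S^{3r}\setminus S$ and vanish outside $S^{4r}$. Split the remainder into $\chi_+$ and $\chi_-$ according to the side of $S$. Let $D_\pm$ be the corresponding components of $\{2r<\dist(\cdot,S)<5r\}$.
\end{enumerate}
Put $f_i=\chi_i(w)J-\chi_i$, which vanishes outside $D_i$. It has integral zero in case (b) by \eqref{eq:degree}, and in case (c) because $h$ is balanced.

Inside $B(z,\ell(z))$ we read $\chi_z(w)$ as $1$ and the other $\chi_i(w)$ as $0$, and we redefine $J$ as follows. First multiply $J-1$ by a cut-off that vanishes on $B(z,0.6\ell(z))$ and equals $1$ outside $B(z,0.7\ell(z))$. Then add a multiple of a rescaled bump function supported in $B(z,\ell(z)/2)$, chosen so that $\int f_z=0$. This multiple is $o(1)$. We have now written
\[
J-1=\sum_if_i,\qquad\int_{D_i}f_i\dx=0,
\]
where each $f_i$ is $o(1)$ in $C^{\gamma/2}$ in the local unit.

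\step3 Correction. Sort the $D_i$ into $n_1=n_1(d)$ families of disjoint sets. Let $J_m$ be $1$ plus the sum of the $f_i$ in the first $m$ families. On a set $D_i$ of the $m$-th family, $J_{m-1}$ and $J_m$ have the same mean $\mu_i$. We apply Lemma~\ref{L:DM} on $D_i$, after rescaling to unit size if $D_i$ is a ball, and set
\[
\xi_m=\Theta[J_{m-1}/\mu_i]^{-1}\circ\Theta[J_m/\mu_i]\quad\text{on }D_i,
\]
with $\xi_m=\id$ outside the sets of the $m$-th family. Then $J_{m-1}(\xi_m)\det\nabla\xi_m=J_m$. Hence $\psi=\xi_1\circ\dots\circ\xi_{n_1}$ satisfies
\[
\det\nabla\psi=J,\qquad\operatorname{Lip}(\psi-\id)=o(1),\qquad|\psi-\id|\leq o(1)\ell,\qquad\psi=\id\text{ outside }S^{5r}.
\]
In particular $\psi^{-1}(P_1)\subset P_{3/4}$, where $J=\det\nabla w$. So $g=w\circ\psi^{-1}$ is admissible on $P_1$ and satisfies the stated bounds. By a change of variables, its flux around $z$ is $\int f_z=0$.
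\end{proof}

The next lemma removes a power-like singularity of the energy along a sphere.

\begin{lemma}\label{L:collapse}
For $N\geq0$, $\beta\in(0,1)$ and $H\geq1$ there are $\eta,C>0$ with the following property. Write $t(x)=|x|-1$. Let $K$ be locally admissible on $A=\{1<|x|<3\}$, with
\[
|K-\id|\leq\eta t^2,\qquad[K]_{C^\beta(A)}\leq H,\qquad\mathcal I:=\int_At^N\Psi(\nabla K)\dx<\infty.
\]
Then there is an admissible $K':B_3\to B_4$ with $K'=K$ for $|x|\geq5/2$ and $E(K',B_3)\leq C\mathcal I$. It depends continuously on $K$ in the uniform norm.
\end{lemma}

\begin{proof}
\step1 Collapsing the sphere. By polar decomposition, $F\in GL^+$ is a product of at most $C\log(|F|+|F^{-1}|)$ matrices from a fixed compact subset of $GL^+$. Hence
\begin{equation}\label{eq:poly}
\Psi(F)\leq C(|F|+|F^{-1}|)^q
\end{equation}
for some $q$. Fix $\kappa\geq1$ with $\kappa d-1-2q\geq N$. Let $\rho:\R^d\setminus\overline{B_1}\to\R^d\setminus\{0\}$ be a radial diffeomorphism with $\rho(x)=t^\kappa x/|x|$ for $t\leq\frac12$ and $\rho(x)=x$ for $t\geq1$. Set
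\[
\widehat K=\rho\circ K\circ\rho^{-1},\qquad\widehat K(0)=0.
\]
For small $\eta$ we have $t/2\leq t\circ K\leq2t$. The map $\widehat K$ is continuous, $|\widehat K-\id|\leq C\eta$, and $\widehat K=K$ for $|x|\geq9/4$. The singular values of $t^{-\kappa}\nabla\rho$ lie between $1/C$ and $C/t$, and $\det\nabla\rho\leq Ct^{\kappa d-1}$. Writing
\[
\nabla\widehat K\circ\rho=\big(t^{-\kappa}\nabla\rho(K)\big)\,\nabla K\,\big(t^{-\kappa}\nabla\rho\big)^{-1}
\]
and using \eqref{eq:poly}, we obtain
\[
E(\widehat K,B_3\setminus\{0\})\leq C\int_At^{\kappa d-1-2q}\,\Psi(\nabla K)\dx\leq C\mathcal I.
\]
A point is removable for $W^{1,p}$, so $\widehat K$ is a deformation of $B_3$.

\step2 The Jacobian. Let $J=\det\nabla\widehat K$. Then $(\log J)\circ\rho=\Phi\circ K-\Phi$, where $\Phi=\log\det\nabla\rho$ is radial and $|\nabla\Phi|\leq C/t$. Thus $|\log J(y)|\leq C\eta|y|^{1/\kappa}$.

Let $0<|y|\leq|y'|$ and $\Delta=|y-y'|$. We have $|\rho^{-1}(y)-\rho^{-1}(y')|\leq C\Delta/|y|$ and $t(\rho^{-1}(y))\geq|y|/C$. Therefore
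\[
|\log J(y)-\log J(y')|\leq C\min\big\{|y|^{-2}\Delta^\beta,\ |y'|^{1/\kappa}\big\}\leq C\Delta^{\beta/(4\kappa)},
\]
where we use the first bound if $\Delta^\beta\leq|y|^4$ and the second otherwise. The constant does not depend on $\eta$. By interpolation, $\|J-1\|_{C^{\beta/(8\kappa)}}$ is as small as we wish if $\eta$ is small.

The flux of $K$ is the same on all subshells of $A$. On $\{s<t<2s\}$ it is $O(s)$, so it vanishes. Applying \eqref{eq:degree} to $\widehat K$, with $\zeta\in C_c(B_{2.9})$ equal to $1$ on $B_{2.7}$, we get $\fint_{B_{5/2}}J=1$. Lemma~\ref{L:DM} on $B_{5/2}$ now provides $K'=\widehat K\circ\Theta[J]^{-1}$. By the bounds above, $J$ depends continuously on $K$ in the uniform norm, hence in $C^{\beta/(8\kappa)}$. This gives the last assertion.
\end{proof}

We can now cancel a map against its inverse at bounded cost.

\begin{lemma}\label{L:cancel}
Let $r=\frac1{100}$, $A=\{11<|x|<19\}$, and let $S$ be $\partial B_{12}$ or $\partial B_{18}$. For $M\geq1$ there are $\delta,C>0$ with the following property. If $h$ is admissible and balanced on $S^{10r}$, with $|h-\id|\leq\delta$ and $E(h,S^{10r})\leq M$, then there is a pair $(\phi,K)$ of random maps such that:
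\begin{enumerate}
\item[(i)] $\phi$ is a volume-preserving $C$-bi-Lipschitz map of $\R^d$, with $|\phi-\id|\leq r$ and $\phi=\id$ outside $A$;
\item[(ii)] the law of $\phi(y)$ has a density bounded by $C$ if $\dist(y,S\cup(\R^d\setminus A))\geq7r$;
\item[(iii)] $K$ is almost surely admissible on $S^{9r}$, with $|K-\id|\leq r$ and $\EE\,E(K,S^{9r})\leq C$;
\item[(iv)] $K=\id$ on $S$ and $K=h^{-1}\circ\phi\circ h$ on $S^{9r}\setminus S^{7r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Constants in this proof may depend on $M$.

\step1 Choice of $\phi$. Let $g$ be given by Lemma~\ref{L:perf}, applied with $Mr^{-d}$ and $\frac1{100}$ in place of $M$ and $\eta$. Put $U=P_2\cap S^{9r}$. For $x\in(\overline{P_2}\cap S^{9r})\setminus S$ the ball $B(x,\ell(x)/2)$ lies in $P_1$, and it contains all preimages of $B^x:=B(x,\ell(x)/4)$. By Lemma~\ref{L:inverse} and Morrey's inequality, $g^{-1}$ is well defined on $B^x$, and
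\begin{equation}\label{eq:holder}
E(g^{\pm1},B^x)\leq C\ell(x)^d,\qquad[g^{\pm1}]_{C^\gamma(B^x)}\leq C\ell(x)^{1-\gamma}.
\end{equation}
Consequently $O=g(U)\cup(A\setminus\overline{S^{6r}})$ is an open subset of $A$. It meets neither $S$ nor the sets $g(\partial B(z,2\ell(z)))$. For $x\in U$ and $y\in O$ define
\[
t(x)=\min\Big\{1,\frac{\dist(x,\bigcup_zB(z,2\ell(z)))}{\ell(x)}\Big\},\qquad t'(y)=\min\Big\{1,\frac{\dist(y,\R^d\setminus O)}{\ell(y)}\Big\}.
\]
The H\"older bounds for $g^{-1}$ and for $g$ give, respectively, the two inequalities
\begin{equation}\label{eq:tt}
C^{-1}t^{1/\gamma}\leq t'\circ g\leq Ct^\gamma\qquad\text{on }U.
\end{equation}
Let $\lambda=2/\gamma^2$. For a small $\eta'>0$ put $\sigma=\eta'\ell\,(t')^\lambda$ on $O$ and $\sigma=0$ elsewhere. This function is $2\lambda\eta'$-Lipschitz. Lemma~\ref{L:random} provides $\phi$, which satisfies (i). Property (ii) holds because $\sigma=\eta'\theta r$ at the points in question.

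\step2 Construction of $K$. Let $K_0=g^{-1}\circ\phi\circ g$ on $U$. By \eqref{eq:holder} and \eqref{eq:tt},
\begin{equation}\label{eq:disp}
|K_0-\id|\leq C\ell^{1-\gamma}(\sigma\circ g)^\gamma\leq C(\eta')^\gamma\ell\,t^2.
\end{equation}
Being a composition of two H\"older maps and a Lipschitz map, $K_0$ has $C^{\gamma^2}$ seminorm at most $H$ on each shell $\{2\ell(z)<|x-z|<6\ell(z)\}$, after rescaling by $2\ell(z)$. Neither $H$ nor the constant in \eqref{eq:disp} depends on $\eta'$. By Lemma~\ref{L:chain}, $K_0$ is almost surely locally admissible on $U$. With $N=\lambda d/\gamma$, the density bound for $\phi$ gives, for a.e.\ $x\in U$,
\[
\EE\,\Psi(\nabla K_0(x))\leq C\,\Psi(\nabla g(x))\,\frac{E(g^{-1},B^x)}{\sigma(g(x))^d}\leq C(\eta')^{-d}\,t(x)^{-N}\,\Psi(\nabla g(x)).
\]
Thus $\EE\int_Ut^N\Psi(\nabla K_0)\dx\leq C(\eta')^{-d}$.

Now fix $\eta'$ so small that, by \eqref{eq:disp}, Lemma~\ref{L:collapse} with parameters $N,\gamma^2,H$ applies on each of the rescaled shells. Let $K$ be the resulting map on each $B(z,6\ell(z))$, and let $K=K_0$ on the rest of $U$, where $t=1$. Summing over $z$ gives $\EE\,E(K,S^{9r}\setminus S)\leq C$. Since $|K-\id|\leq15\ell$, the map $K$ extends continuously by the identity on $S$. It therefore belongs to $W^{1,p}(S^{9r})^d$, and (iii) and (iv) follow.
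\end{proof}

The last ingredient is an extension theorem of Schoenflies type with control of the energy.

\begin{lemma}\label{L:fill}
For $M\geq1$ there are $\delta,C>0$ with the following property. Let $h$ be admissible and balanced on $\{1<|x|<50\}$, with energy at most $M$ and $|h-\id|\leq\delta$. Then there is an admissible $G$ on $B_{50}$ with $G=h$ for $|x|\geq20$, $|G-\id|\leq1$ and $E(G,B_{50})\leq C$.
\end{lemma}

\begin{proof}
Let $f=\frac12h(2\,\cdot)$. It suffices to find an admissible $G$ on $\{10<|x|<20\}$, with bounded energy and $|G-\id|\leq1$, such that
\begin{equation}\label{eq:goal}
G=f\ \text{ near }\partial B_{10},\qquad G=h\ \text{ near }\partial B_{20}.
\end{equation}
Indeed, the maps $2^{-k}G(2^k\cdot)$, $k\geq0$, then fit together and extend continuously to the origin, and their energies form a geometric series.

\step1 A transition in the opposite direction. Let $\omega$ be a radial diffeomorphism of $\R^d$ with $\omega(x)=x$ for $|x|\leq14$ and $\omega(x)=2x$ for $|x|\geq16$. On $\{2<|x|<24\}$ consider $m_0=\omega^{-1}\circ h\circ\omega$. Its Jacobian $J=\det\nabla\omega/(\det\nabla\omega)\circ m_0$ equals $1$ outside $D=\{13.5<|x|<16.5\}$. By Morrey's inequality and interpolation, $\|J-1\|_{C^{\gamma/2}}\to0$ as $\delta\to0$.

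Apply \eqref{eq:degree} to $m_0$, with $\zeta$ equal to $1$ on $\{10\leq|x|\leq20\}$. The two zones where $\zeta$ varies contribute, up to sign, the fluxes of $h$ and $f$, which vanish. Hence $\fint_DJ=1$. The map $m=m_0\circ\Theta[J]^{-1}$ is admissible, has bounded energy, and is uniformly close to the identity for small $\delta$. It equals $h$ for $|x|\leq13.5$ and $f$ for $|x|\geq16.5$.

\step2 Reversal. The map $f\circ m^{-1}\circ h$ satisfies \eqref{eq:goal}, but we have no bound on its energy. Let $r=\frac1{100}$. Lemma~\ref{L:cancel} gives $(\phi^-,K^-)$ for $h$ and $\partial B_{12}$. With an independent parameter, it gives $(\phi^+,K^+)$ for $f^{-1}$ and $\partial B_{18}$. Define
\[
L^-=\begin{cases}\id&10<|x|\leq12,\\K^-&12\leq|x|<12+9r,\\m^{-1}\circ\phi^-\circ h&12+8r<|x|<17,\end{cases}\qquad
L^+=\begin{cases}f\circ\phi^+\circ m^{-1}&13<|x|<18-8r,\\K^+&18-9r<|x|\leq18,\\\id&18\leq|x|<21.\end{cases}
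\]
The definitions are consistent by (iv). In both triple compositions, $\phi^\pm$ is evaluated only at points covered by (ii). So Lemma~\ref{L:chain}, \eqref{eq:Psi} and Fubini's theorem show that these compositions are almost surely admissible, with mean energy at most $C$ times the product of the energies of the two outer factors. Together with (iii), this bounds the mean energy of $L^\pm$. Now set
\[
G=\begin{cases}f\circ\phi^+\circ L^-&10<|x|<16,\\L^+\circ\phi^-\circ h&14<|x|<20.\end{cases}
\]
On the overlap both expressions equal $f\circ\phi^+\circ m^{-1}\circ\phi^-\circ h$. By (i), $G$ satisfies \eqref{eq:goal}, and $|G-\id|\leq\frac1{10}$ for small $\delta$.

For $|x|<12$ we have $G=f\circ\phi^+$, and for $|x|>18.25$ we have $G=\phi^-\circ h$. In these regions the energy is bounded by (i). On $\{11.5<|x|<16\}$ we condition on $L^-$ and average over the independent map $\phi^+$, using (ii) and Lemma~\ref{L:chain} as before. On $\{14<|x|<18.5\}$ we condition on $L^+$ and average over $\phi^-$. These four open regions cover the shell. Hence $G$ is almost surely admissible and has bounded mean energy, and a suitable choice of the parameters completes the proof.
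\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:glue}]
Let $S=\partial B_1$. Since $h$ is admissible on $B_2$, it is balanced on $S^{10r}$. Let $g$ be given by Lemma~\ref{L:perf}, with $\eta$ to be chosen. For $z\in Z$ consider the map
\[
x\mapsto\frac{g(z+\ell(z)x)-z}{\ell(z)},\qquad1<|x|<50.
\]
It is admissible and balanced, its displacement is at most $2\eta$, and by \eqref{eq:local} its energy is at most $CM$, with $C$ independent of $\eta$ and $r$. Choose $\eta=\eta(M)$ so that Lemma~\ref{L:fill} applies. This fixes $\delta(M,r)$.

Let $v$ be the rescaled extension on each ball $B(z,50\ell(z))\subset B_1$, and let $v=g$ on the rest of $B_1\cap S^{10r}$. On $B_{1-6r}$ put $v=h$. By \eqref{eq:local} and a Whitney cover,
\[
E(v,B_1\setminus B_{1-6r})\leq CM|S^{7r}|+C(M)\sum_{z\in Z}\ell(z)^d\leq C(M)r.
\]
Finally, $|v-\id|\leq C\dist(\cdot,S)$, so $v\in\id+W_0^{1,p}(B_1)^d$.
\end{proof}

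\section{The lower bound -- proof of Theorem~\ref{T:main}}\label{S:lower}

\begin{proof}[Proof of Theorem~\ref{T:main}]
\step1 Proof of (i). We use the blow-up method of Fonseca and M\"uller \cite{FM}. Passing to a subsequence, we may assume that $F_\e(u_\e)$ converges to a finite limit and that $W(\frac x\e,\nabla u_\e)\dx$ converges weakly$^*$ to a measure $\mu$ on $\Omega$. Then $u_\e\to u$ weakly in $W^{1,p}$ and uniformly, and $\det\nabla u_\e\rightharpoonup\det\nabla u$ in $L^{p/d}$. It follows that $\nabla u\in\Sigma$ a.e. In the compressible case this uses the bound $(\det F)^{1-p/d}\leq C\Psi(F)$, which follows from \eqref{eq:Psi}, and the convexity of $s\mapsto s^{1-p/d}$.

At a.e.\ $x_0\in\Omega$, the map $u$ is differentiable with $F=\nabla u(x_0)\in\Sigma$, the density $\mu_0=\frac{\mathrm d\mu}{\mathrm dx}(x_0)$ is finite, and
\begin{equation}\label{eq:leb}
\lim_{\rho\to0}\frac{\mu(\overline B(x_0+\rho x,\rho s))}{|B_{\rho s}|}=\mu_0\qquad\text{for all }x\in\R^d,\ s>0.
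\end{equation}
Since $\lim F_\e(u_\e)\geq\mu(\Omega)$, it suffices to show $\mu_0\geq\oW(F)$ at such points. Consider the admissible maps
\[
h_{\e,\rho}(x)=\rho^{-1}F^{-1}\big(u_\e(x_0+\rho x)-u(x_0)\big),\qquad x\in B_2 .
\]
Fix $r\in(0,\frac1{100}]$. There are finitely many balls of radius $2r$ in $B_2$ such that every $B(x,r)$ with $x\in B_{3/2}$ lies in one of them. Also $\Psi(F^{-1}\nabla u_\e)\leq C_F(1+W(\frac\cdot\e,\nabla u_\e))$. Hence \eqref{eq:leb} gives
\[
\limsup_{\rho\to0}\,\limsup_{\e\to0}\,\sup_{x\in B_{3/2}}r^{-d}E(h_{\e,\rho},B(x,r))<M,
\]
where $M$ depends on $F$ and $\mu_0$, but not on $r$. By differentiability, $\|h_{\e,\rho}-\id\|_{L^\infty(B_2)}\to0$ in the same iterated limit.

Thus, for every small $\rho$ and all sufficiently small $\e$, Proposition~\ref{P:glue} applies to $h_{\e,\rho}$ and yields a map $v_{\e,\rho}$. On $B=B(x_0,\rho)$ put
\[
\widetilde u_\e(x)=u(x_0)+\rho F\,v_{\e,\rho}\big(\tfrac{x-x_0}\rho\big).
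\]
This map has affine boundary values with gradient $F$, and it agrees with $u_\e$ on $B(x_0,(1-6r)\rho)$. By \eqref{eq:ball},
\[
\oW(F)\leq\liminf_{\e\to0}\fint_BW(\tfrac x\e,\nabla\widetilde u_\e)\dx\leq\frac{\mu(\overline B)}{|B|}+C\Psi(F)\,C(M)\,r .
\]
Letting $\rho\to0$ and then $r\to0$ gives $\oW(F)\leq\mu_0$.

\step2 Proof of (ii) and of the properties of $\oW$. Since $p>d$, every minor of $F+\nabla\varphi$, for $\varphi\in W_0^{1,p}(kY)^d$, has the corresponding minor of $F$ as its mean. Hence $\oW=+\infty$ outside $\Sigma$, and Jensen's inequality gives $\oW\geq\frac1c\Psi-c$ on $\Sigma$. If $\int_\Omega\oW(\nabla u)\dx<\infty$, then Theorem~\ref{T:upper} applies, and together with (i) it gives (ii). Otherwise we take $u_\e=u$ and use (i).

As a $\Gamma$-limit, $u\mapsto\int_\Omega\oW(\nabla u)\dx$ is lower semicontinuous with respect to $L^1$ convergence. Testing with affine maps shows that $\oW$ is lower semicontinuous, so it is continuous on $\Sigma$ by Lemma~\ref{L:cell}. Testing on $\Omega=Y$ with $Fx+\varphi(nx)/n$, where $\varphi\in W_0^{1,p}(Y)^d$ is extended periodically, gives $W^{1,p}$-quasiconvexity.
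\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:lsc}]
If $W$ is $W^{1,p}$-quasiconvex, then $\oW=W$ by scaling. Theorem~\ref{T:main}(i) then gives lower semicontinuity, and the direct method gives minimizers. The converse, due to \cite{BM}, follows from the test with $Fx+\varphi(nx)/n$ on a cube in $\Omega$.
\end{proof}

\begin{remark}[What remains open]
The proof of Lemma~\ref{L:fill} uses the inverse of a deformation on a set of positive volume, which is why we need the last condition in \eqref{eq:Psi}. The proof of Lemma~\ref{L:cancel} uses H\"older continuity, which is why we need $p>d$. Thus for growth like $|F|^p$ alone in dimension $d\geq3$, and for neo-Hookean materials, we obtain only the upper bound of Theorem~\ref{T:upper}. We also do not decide whether Lipschitz competitors suffice in \eqref{eq:cell}. Under Assumption~\ref{A2}, Theorem~\ref{T:main} shows that the upper bound of \cite{RS} is sharp exactly when they do.
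\end{remark}

\end{document}
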